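\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\QED}{\hfill$\square$\medskip}

\begin{document}

\title{The spectrum of the XXZ chain at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When the anisotropy of the spin-$\frac12$ XXZ chain is given by a root of
unity, the six-vertex transfer matrix has large eigenspaces, and Bethe's
equations fail to label its eigenvectors.
We determine all eigenvalues and their multiplicities, for every root of
unity, length, magnetization and unitary twist.
The homogeneous periodic chain is included.
Each multiplicity is a binomial coefficient, which counts the factors of a
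given degree of the Drinfeld polynomial introduced by Fabricius and McCoy.
We prove that the roots of this polynomial are real and simple.
In the sectors with loop algebra symmetry, the state space is the direct sum
of eigenspaces of dimension $2^D$, one for each admissible solution of
Baxter's equation, where $D$ is the degree of its Drinfeld polynomial.
\end{abstract}
\maketitle

\section{Statement of the main result}

Fix $N\geq2$ and a number $q$ such that $\omega=q^2$ is a primitive $N$th
root of unity. The six-vertex $R$-matrix on $\C^2\otimes\C^2$ is
$$
R(x,y)=\begin{pmatrix}a&0&0&0\\0&b&c&0\\0&c&b&0\\0&0&0&a\end{pmatrix},
\qquad
\begin{array}{l}
a=q^{-1}x-qy,\\ b=x-y,\\ c=(q^{-1}-q)\sqrt x\sqrt y .
\end{array}
$$
Let $K={\rm diag}(\zeta,1)$ in the basis $\uparrow,\downarrow$ of $\C^2$.
The transfer matrix on $(\C^2)^{\otimes n}$ with twist $\zeta$ and
inhomogeneities $x_1,\ldots,x_n$ is
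$$
 t(x)\ =\ {\rm tr}_0\bigl(K_0\,R_{0n}(x,x_n)\cdots R_{01}(x,x_1)\bigr).
$$
This is a polynomial in $x$ with commuting coefficients. If all $x_j=1$, its
logarithmic derivative at $x=1$ gives the XXZ Hamiltonian with anisotropy
$(q+q^{-1})/2$. The periodic chain has $\zeta=1$.

Let $\HH_M$ be the invariant subspace with $M$ down spins, and put
$$
 T(x)=q^{-M}\,t(x)|_{\HH_M},\qquad \kappa=\zeta q^{n-2M},\qquad
 \varphi(x)=\prod_{j=1}^n(x-x_j).
$$
We call the parameters {\it unitary} if $|\kappa|=1$ and all $x_j$ are
positive real numbers, not necessarily distinct. In that case $T(x)$ is
diagonalizable. Each of its joint eigenvalues is a polynomial of the form
\begin{equation}\label{ends}
 \Lambda(x)\ =\ (\omega^{-M}+\kappa\,\omega^{M-n})\,x^n+\cdots+
 (1+\kappa)\,\varphi(0).
\end{equation}
The Bethe ansatz seeks these eigenvalues through {\it Baxter's equation}
\begin{equation}\label{baxter}
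 \Lambda(x)\,Q(x)\ =\ \varphi(x)\,Q(x/\omega)+\kappa\,\varphi(x/\omega)\,Q(\omega x).
\end{equation}

We write $f^\sigma(x)=f(\omega x)$. The {\it Wronskian} of two polynomials is
$$
 W_\kappa(A,B)\ =\ \kappa\,A^\sigma B-A\,B^\sigma ,
$$
and the {\it Fabricius--McCoy sum} of a non-zero $Q$ is the rational function
\begin{equation}\label{FM}
 F_{\kappa,Q}(x)\ =\ \frac1N\sum_{k=0}^{N-1}
 \frac{\kappa^{-k}\,\varphi(\omega^kx)}{Q(\omega^kx)\,Q(\omega^{k+1}x)}\,.
\end{equation}
If $\kappa^N=1$, then $F_{\kappa,Q}$ is a power of $x$ times a function of
$x^N$.

\begin{thm}\label{main}
Let the parameters be unitary. A polynomial $\Lambda$ of the
form~\eqref{ends} is an eigenvalue of $T(x)$ on $\HH_M$ if and only if it
satisfies one of two mutually exclusive conditions.
\begin{enumerate}
\item[(a)] There are polynomials $Q_+,Q_-$ of degrees at most $M$ and $n-M$
such that $W_\kappa(Q_+,Q_-)=\varphi$ and $Q_+$ solves~\eqref{baxter}.
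In this case $\Lambda$ has multiplicity one.
\item[(b)] We have $\kappa^N=1$, and~\eqref{baxter} has a non-zero polynomial
solution. If $Q$ is one of least degree, then $F_{\kappa,Q}=x^kP(x^N)$ for
an integer $k$ and a polynomial $P$ with $P(0)\neq0$, and
$$
 0\ \leq\ j\ \leq\ \deg P,\qquad\mbox{where}\quad
 j=\left\lfloor\frac{M-\deg Q}{N}\right\rfloor .
$$
In this case $\Lambda$ has multiplicity $\binom{\deg P}{j}$.
\end{enumerate}
\end{thm}

For example, take $N=3$, $n=6$, $\kappa=1$ and $\varphi=(x-1)^6$. Then $Q=1$
gives $\Lambda=(x-1)^6+(x/\omega-1)^6$ and $F_{1,Q}=x^6-20x^3+1$. This
eigenvalue has multiplicities $1,2,1$ on $\HH_0,\HH_3,\HH_6$.

The binomial coefficient counts factors of $P$, as the next theorem makes
clear. A polynomial $Q$ is {\it reduced} if it has no factor $x^N-a$ and
$Q(0)\neq0$. Suppose $\kappa^N=1$. A {\it Bethe polynomial} for $\kappa$ is a
monic reduced polynomial $Q$ such that both $F_{\kappa,Q}$ and the function
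$\Lambda$ defined by~\eqref{baxter} are polynomials.

\begin{thm}\label{roots}
Let all $x_j$ be positive and let $\kappa=\omega^e$ with $0\leq e<N$. Let $Q$
be a Bethe polynomial for $\kappa$ of degree $m$, where $2m+e\leq n$. Then
$F_{\kappa,Q}=x^eP(x^N)$, where $P$ is a non-zero polynomial of degree exactly
$$
 D\ =\ \left\lfloor\frac{n-2m-e}{N}\right\rfloor .
$$
The roots of $P$ are non-zero, real and simple.
\end{thm}

Deguchi, Fabricius and McCoy~\cite{DFM} traced the degeneracies at roots of
unity to an action of the loop algebra of $\mathfrak{sl}_2$. Fabricius and
McCoy~\cite{FM1,FM2} showed that Bethe's equations leave the {\it exact
strings} $x^N-a$ undetermined, and they proposed~\eqref{FM} as the Drinfeld
polynomial of a multiplet. Baxter~\cite{Bax} discussed the resulting
completeness problem. Deguchi~\cite{Deg} proved that regular Bethe vectors in
certain sectors have the proposed highest weight. Korff~\cite{Kor} and Miao,
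Lamers and Pasquier~\cite{MLP} related exact strings to the roots
of~\eqref{FM}, and Hou, Jiang and Miao~\cite{HJM} tested completeness by
computation. To our knowledge it had not been proved that these multiplets
account for all states, that every admissible solution occurs, or that the
roots of $P$ are simple.

For generic parameters, completeness is due to Tarasov and
Varchenko~\cite{TV}. For the homogeneous XXX chain it is due to Mukhin,
Tarasov and Varchenko~\cite{MTV1}, and Chernyak, Leurent and Volin~\cite{CLV}
treated rational chains of higher rank. From \cite{MTV1,MTV2,CLV} we take the
principle that an algebra which acts faithfully by normal operators is
reduced. At a root of unity the Wronski map acquires base points, and the
main work is to apply that principle on suitable blow-ups.

Section 2 treats twists with $\kappa^N\neq1$ and gives a criterion for
passing to the limit. Section 3 collects identities for Bethe polynomials.
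Both theorems are proved in Section 4, and Section 5 specializes them to the
periodic chain.

\section{The Wronski variety}

Let $\Omega=\{x\neq0:|\arg x|<\pi/N\}$. An orbit $\{\omega^kx\}$ meets
$\Omega$ in at most one point. Let $\BB$ be the set of pairs
$(\kappa,\varphi)$, where $\kappa\in\C$ and $\varphi$ is a polynomial of
degree $n$ with all roots in $\Omega$. This is a connected manifold of
dimension $n+2$. When $\varphi$ is not monic, we multiply $T$ by its leading
coefficient. Let $\BB^\circ\subset\BB$ be the subset where $\kappa^N\neq1$.

\begin{lemma}\label{facts}
The transfer matrix has the following properties.
\begin{enumerate}
\item $T(x_j)\,T(\omega x_j)=\kappa\,\varphi(x_j/\omega)\,\varphi(\omega x_j)$.
\item At unitary parameters, $T(x_j)/\varphi(x_j/\omega)$ is a unitary
operator.
\item For $\kappa=0$ and monic $\varphi$, the eigenvalues are
$$\Lambda_I=\prod_{j\in I}(x/\omega-x_j)\prod_{j\notin I}(x-x_j),
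\qquad I\subset\{1,\ldots,n\},\quad |I|=M.$$
\item Permuting the $x_j$ conjugates $T$. Near a point of $\Omega^n$ whose
equal entries are adjacent, there is an invertible holomorphic matrix
$C(x_1,\ldots,x_n)$ such that $CTC^{-1}$ is a holomorphic function on $\BB$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof. }
The matrix $R(y,y)$ is $a(y,y)$ times the flip $\Pi$, and $R(\omega y,y)$ has
rank one. Hence $t(x_j)t(\omega x_j)$ equals the quantum determinant, which
is a scalar; see~\cite{WYCS}. Evaluating this scalar on $\HH_0$ gives (1).
The operator $t(x_j)$ is $q^n\varphi(x_j/\omega)$ times a product of $K_j$ and
matrices $R(x_j,x_k)/a(x_j,x_k)$. For positive arguments $b$ is real, $c$ is
imaginary and $|a|^2=|b|^2+|c|^2$, which gives (2). For $\kappa=0$ the
off-diagonal entries of $t(x)$ move down spins in one direction only. So
$t(x)$ is triangular, and its diagonal gives (3).

The matrices $\check R=\Pi R/a$ are holomorphic on $\Omega^2$. They satisfy
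the Yang--Baxter equation, $\check R(x,y)\check R(y,x)=1$, and
$\check R(y,y)=1$. They therefore define matrices $\rho_w({\bf x})$, for
$w\in S_n$ and ${\bf x}\in\Omega^n$, which conjugate the transfer matrix for
${\bf x}$ into that for $w{\bf x}$, and
$\rho_{vw}({\bf x})=\rho_v(w{\bf x})\rho_w({\bf x})$. Let $C$ be the sum of
the $\rho_w$ over the stabilizer of the given point. Every summand is the
identity at that point, and $C(w{\bf x})=C({\bf x})\rho_w({\bf x})^{-1}$ for
$w$ in the stabilizer. Thus $CTC^{-1}$ is invariant under the stabilizer,
which proves (4).
\QED

The equation dual to~\eqref{baxter} is
\begin{equation}\label{dual}
 \Lambda(x)\,Q(x)\ =\ \kappa\,\varphi(x)\,Q(x/\omega)+\varphi(x/\omega)\,Q(\omega x).
\end{equation}

\begin{lemma}\label{wronski}
Let $(\kappa,\varphi)\in\BB$ and let $Q_+,Q_-$ be non-zero rational functions.
\begin{enumerate}
\item If $Q_+$ solves~\eqref{baxter}, then $Q_-$ solves~\eqref{dual} if and
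only if $W_\kappa(Q_+,Q_-)/\varphi$ is $\sigma$-invariant. If moreover the
Wronskian is a polynomial of degree at most $n$, this ratio is constant.
\item If $Q_\pm$ are polynomials with $W_\kappa(Q_+,Q_-)=\varphi$, then they
solve \eqref{baxter} and~\eqref{dual} with
\begin{equation}\label{Lambda}
 \Lambda(x)=\kappa^2Q_+(\omega x)\,Q_-(x/\omega)-Q_+(x/\omega)\,Q_-(\omega x).
\end{equation}
This polynomial satisfies the identity in Lemma~\ref{facts}{\rm (1)}.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof. }
Write $W$ for the Wronskian. Multiply the right sides of~\eqref{baxter}
and~\eqref{dual} by $Q_-$ and $Q_+$, respectively. Their difference is
$\varphi(x/\omega)W(x)-\varphi(x)W(x/\omega)$. The poles of an invariant
function form whole orbits, and the roots of $\varphi$ contain no orbit. This
proves (1). Formula~\eqref{Lambda} is checked by substitution. The last
assertion is the Pl\"ucker relation, at $x=x_j$, for the four vectors
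$(\kappa^kQ_+(\omega^kx),Q_-(\omega^kx))$ with $-1\leq k\leq2$. It extends to
$\kappa=0$ by continuity.
\QED

Regard $Q_+$ and $Q_-$ as points of the projective spaces $\PP^M$ and
$\PP^{n-M}$ of polynomials of degrees at most $M$ and $n-M$. Let
$$
 Y^\circ\ \subset\ \BB^\circ\times\PP^M\times\PP^{n-M}
$$
be the set where $W_\kappa(Q_+,Q_-)$ is a non-zero multiple of $\varphi$. It
is a manifold of dimension $n+2$. The {\it Wronski variety} $Y$ is its closure
in $\BB\times\PP^M\times\PP^{n-M}$. The projection $\pi:Y\to\BB$ is proper.
Baxter's equation for $Q_+$ defines a polynomial $\Lambda$ which varies
continuously on $Y$.

\begin{prop}\label{generic}
The map $\pi:Y^\circ\to\BB^\circ$ is finite of degree $\binom nM$. The values
of $\Lambda$ on a fiber, counted with multiplicity, are the eigenvalues of
$T$. The map $(\pi,\Lambda)$ is a closed embedding of $Y^\circ$ into
$\BB^\circ\times\C^{n+1}$.
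\end{prop}

\noindent{\bf Proof. }
If $W_\kappa(Q_+,Q_-)=0$, then $f=Q_-/Q_+$ satisfies $f^\sigma=\kappa f$, so
$\kappa^N=1$. For the other values of $\kappa$, the Wronskian is a bilinear map
$\PP^M\times\PP^{n-M}\to\PP^n$ without base points. Such a map is finite of
degree $\binom nM$.

Take $\kappa=0$ and distinct $x_j$. Then $W_0=-Q_+Q_-^\sigma$, so the fiber has
$\binom nM$ points, and $\Lambda$ takes the values $\Lambda_I$ on them. Near
this fiber, both the values of $\Lambda$ and the eigenvalues of $T$ satisfy
$\Lambda(0)=(1+\kappa)\varphi(0)$ and the $n$ equations of
Lemma~\ref{facts}(1). Up to non-zero factors, the differentials of these
equations at $\Lambda_I$ are the evaluations at $0$, at $\omega x_j$ for
$j\in I$, and at $x_j$ for $j\notin I$. These $n+1$ points are distinct, so
the solution near $\Lambda_I$ is unique. This proves the second assertion on
an open set, and hence on the connected manifold $\BB^\circ$.

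Let $Q'$ be any solution of~\eqref{baxter} of degree at most $M$. By
Lemma~\ref{wronski}, $W_\kappa(Q'-\lambda Q_+,Q_-)=0$ for some constant
$\lambda$, and so $Q'=\lambda Q_+$. By Cramer's rule, $Q_+$ is locally a
holomorphic function of $(\kappa,\varphi,\Lambda)$. The same holds for $Q_-$.
\QED

In particular, the spectrum is simple on a dense open subset of $\BB$, and
$\Lambda$ is an eigenvalue at every point of $Y$. The next result is used
both to count points of $Y$ and to rule out degenerate Bethe polynomials.

\begin{prop}\label{criterion}
Let $b\in\BB$ be unitary. Let $(X,p)$ be a germ of a complex manifold of
dimension $n+2$, with a holomorphic map to $(\BB,b)$ for which $p$ is isolated
in its fiber. Suppose that over $\BB^\circ$ this map lifts to an injective
holomorphic map into $Y^\circ$. Then $X\to\BB$ is a local isomorphism at $p$.
\end{prop}

\noindent{\bf Proof. }
Choose a representative $X$ which is finite over a small polydisc $V$ around
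$b$. Use Lemma~\ref{facts}(4) to regard $T$ as a function on $V$. Over
$V^\circ=V\cap\BB^\circ$ the map from $X$ to $Y^\circ$ is an open embedding.
It is proper, so its image is also closed.

Let $f$ be a bounded holomorphic function on $X$, extended by zero to the rest
of $Y^\circ$ over $V^\circ$. By Proposition~\ref{generic}, $f$ is locally a
holomorphic function of $(\kappa,\varphi,\Lambda)$. Substituting $T$ for
$\Lambda$ gives a holomorphic matrix $\hat f$ on $V^\circ$. Where the spectrum
is simple, $\hat f$ acts on each eigenline by the corresponding value of $f$.
Lagrange interpolation shows that $\hat f$ becomes bounded when multiplied by
the discriminant of $T(x_0)$, for a general $x_0$. So $\hat f$ is meromorphic
on $V$.

Consider a unitary point of $V^\circ$ with distinct $x_j$ and simple spectrum.
Such points are dense among the unitary points. An eigenvalue is determined by
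its values at the $x_j$, so by Lemma~\ref{facts}(2) the eigenlines are
orthogonal. Thus $C^{-1}\hat fC$ is a normal operator of norm at most
$\sup|f|$.

Suppose that $\hat f$ has a pole of order $k\geq1$ along the hypersurface
$\kappa^N=1$. By this bound, $(\kappa^N-1)^k\hat f$ vanishes at all unitary
points of the hypersurface. These include a totally real submanifold of
maximal dimension, so it vanishes on the hypersurface, a contradiction. Hence
$\hat f$ is holomorphic on $V$, and $C^{-1}\hat fC$ is normal at $b$ by
continuity.

Now $\OO_{X,p}$ acts on $\OO_{\BB,b}\otimes\HH_M$, with its unit acting as a
non-zero idempotent. The image $E$ of this idempotent is free over
$\OO_{\BB,b}$, so it has depth $n+2$. The ring $\OO_{X,p}$ is regular, so $E$
is free over it by the Auslander--Buchsbaum formula. Therefore the Artinian
ring $\OO_{X,p}/\mathfrak m_b\OO_{X,p}$ acts faithfully on $E/\mathfrak m_bE$.
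Its maximal ideal acts by operators which are nilpotent and normal, hence
zero. So this ring is $\C$.
\QED

The same continuity argument shows that $T(x)$ is normal, and so
diagonalizable, at every unitary point.

\section{Bethe polynomials}

Throughout this section $(\kappa,\varphi)\in\BB$ and $\kappa=\omega^e$ with
$0\leq e<N$. A rational function $G$ has {\it multiplier} $\chi$ if
$G^\sigma=\chi G$. Let $U_\chi(d)$ be the space of polynomials of degree at
most $d$ with multiplier $\chi$. If $Q$ is reduced, $G$ has a multiplier, and
$GQ$ is a polynomial, then $G$ is a polynomial.

The sum $F_{\kappa,Q}$ is the component of $\varphi/(QQ^\sigma)$ in the
$\kappa$-eigenspace of $\sigma$. On the other hand,
\begin{equation}\label{telescope}
 \frac{W_\kappa(Q,S)}{QQ^\sigma}\ =\ \kappa f-f^\sigma,\qquad f=S/Q,
\end{equation}
has no component in this eigenspace.

Let $G$ have multiplier $\chi$ and let $H$ have multiplier $\kappa\chi$. Then
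$GQ$ solves \eqref{baxter} for $(\kappa,\Lambda)$ if and only if $Q$ solves it
for $(\kappa\chi^2,\chi\Lambda)$. Direct substitution also gives
\begin{gather}
 F_{\kappa\chi^2,Q}\ =\ \chi\,G^2F_{\kappa,GQ},\label{Fscale}\\
 W_\kappa(GQ,B)+W_\kappa(A,HQ)\ =\ \chi^{-1}\,W_{\kappa\chi^2}(Q,\,GB-HA).
 \label{Wscale}
\end{gather}

\begin{lemma}\label{rankone}
Suppose that $Q$ solves~\eqref{baxter} and $F_{\kappa,Q}\neq0$. Then every
non-zero rational solution $Q'$ has the form $Q\cdot h(x^N)$, and
$F_{\kappa,Q'}\neq0$.
\end{lemma}

\noindent{\bf Proof. }
The function $x^eQ'$ solves~\eqref{dual}, so $W_\kappa(Q,x^eQ')=g\varphi$ with
$g$ invariant. If $g\neq0$, then $\varphi=W_\kappa(Q,x^eQ'/g)$, and
\eqref{telescope} gives $F_{\kappa,Q}=0$. Hence $g=0$ and $Q'/Q$ is invariant.
Now apply~\eqref{Fscale}.
\QED

\begin{lemma}\label{split}
Let $Q$ be a Bethe polynomial of degree $m$ with $2m+e\leq n$. Then there is a
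polynomial $S$ of degree at most $n-m$ such that
\begin{equation}\label{star}
 \varphi\ =\ W_\kappa(Q,S)+QQ^\sigma F_{\kappa,Q}.
\end{equation}
\end{lemma}

\noindent{\bf Proof. }
The function $g=\varphi/(QQ^\sigma)-F_{\kappa,Q}$ equals $\kappa f-f^\sigma$,
where $f$ is a linear combination of the translates of $g$ under $\sigma$. The
finite poles of $f$ lie on the orbits of roots of $Q$. We may add to $f$ any
function with multiplier $\kappa$, and we must make $Qf$ a polynomial.

Write one such orbit as $u_1,\ldots,u_N$, where $u_{k+1}=\omega u_k$ and
$\varphi(u_k)\neq0$ for $k<N$. At $x=u_k$ with $1<k<N$, both coefficients on
the right of~\eqref{baxter} are non-zero. If $Q$ vanished at two consecutive
terms of this list, it would vanish at all of them. So it does not, as $Q$ is
reduced.

Choose a term at which $Q\neq0$. Make $f$ regular there by subtracting a
function with multiplier $\kappa$ whose finite poles lie on this orbit.
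Baxter's equation gives
$$
 \kappa^2f(x/\omega)-f(\omega x)\ =\ \kappa\,g(x/\omega)+g(x)\ =\
 \frac{\Lambda(x)}{Q(x/\omega)\,Q(\omega x)}-2F_{\kappa,Q}(x).
$$
Together with $\kappa f-f^\sigma=g$, this shows that $f$ is regular at every
$u_k$ with $Q(u_k)\neq0$. Each remaining term is adjacent to such a term, so
the order of the pole of $f$ there is at most the order of the zero of $Q$.
After treating every orbit, $S=Qf$ is a polynomial which
satisfies~\eqref{star}.

Suppose $d=\deg S>n-m$. Since $\deg F_{\kappa,Q}\leq n-2m$, the leading terms
of the Wronskian cancel, so $\omega^{d-m}=\kappa$. We may then lower $d$ by
subtracting a multiple of $x^{d-m}Q$ from $S$.
\QED

\begin{lemma}\label{endpoints}
Let $\Lambda$ have the form~\eqref{ends}. Let $Q_\pm$ be non-zero Laurent
polynomials such that $Q_+$ solves~\eqref{baxter} and $Q_-/Q_+$ has multiplier
$\kappa$. Then the following hold modulo $N$.
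\begin{enumerate}
\item Either ${\rm ord}_0\,Q_+\equiv0$ or ${\rm ord}_0\,Q_-\equiv0$.
\item Either $\deg Q_+\equiv M$ or $\deg Q_-\equiv n-M$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof. }
Let $d_\pm=\deg Q_\pm$, so that $\omega^{d_--d_+}=\kappa$. The top
coefficients in~\eqref{baxter} give
$\omega^{-d_+}+\kappa\omega^{d_+-n}=\omega^{-M}+\kappa\omega^{M-n}$. The two
summands on either side have the same product. So $\omega^{-d_+}$ is
$\omega^{-M}$ or $\kappa\omega^{M-n}$, which is (2). The lowest coefficients
give (1) in the same way.
\QED

\section{Construction of local models}

The following proposition is all of Theorem~\ref{roots} except for the reality
of the roots. Theorem~\ref{main} depends on it.

\begin{prop}\label{simple}
In the situation of Theorem~\ref{roots}, the polynomial $P$ satisfies
$P(0)\neq0$, has degree $D$, and has no repeated root.
\end{prop}

\noindent{\bf Proof. }
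Replace $\omega,\varphi,Q,\kappa$ by $\omega^{-1}$, $x^n\varphi(1/x)$,
$x^mQ(1/x)$, $\kappa\omega^{2m-n}$. Up to scalars, this preserves the
hypotheses. It replaces $e$ by $n-2m-e-ND$, and it reverses $P$ as a
polynomial of degree at most $D$. Hence it is enough to exclude two cases.
\begin{enumerate}
\item[I.] $P(0)=0$. This allows $P=0$. Here $e>0$, since
$F_{1,Q}(0)=\varphi(0)/Q(0)^2$. Put $G=x^e$, $H=1$ and $\nu=\kappa^{-1}$.
\item[II.] $P\neq0$ has a repeated root $a\neq0$. Put $G=x^N-a$, $H=x^e$ and
$\nu=\kappa$.
\end{enumerate}
Let $\chi$ be the multiplier of $G$. In both cases $H$ has multiplier
$\nu\chi$ and $\kappa=\nu\chi^2$. Also, $G^2$ divides $F_{\kappa,Q}$, and $G$
does not divide $H$. Set $M=m+\deg G$ and note that $\deg HQ\leq n-M$. We
shall contradict Proposition~\ref{criterion} for $\HH_M$ at the unitary point
$(\nu,\varphi)$.

{\it The germ.}
In Case I let ${\mathcal A}$ be the space of polynomials of degree less than
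$e$. In Case II let ${\mathcal A}$ be a complement, in the polynomials of
degree less than $N$, to the line spanned by the remainder of $Q$ modulo $G$.
Let ${\mathcal E}$ be a complement to
$$
 {\mathcal K}\ =\ GQ\cdot U_\nu(n-2M)\ \oplus\ \C\cdot HQ
$$
in the polynomials of degree at most $n-M$. Let $\tilde Q$ range over the
monic polynomials of degree $m$ near $Q$. Put $\tilde G=G$ in Case I, and
$\tilde G=x^N-\tilde a$ with $\tilde a$ near $a$ in Case II. By the choice of
${\mathcal A}$, the map
\begin{equation}\label{chart}
 (\tilde Q,\tilde G,A')\ \longmapsto\ \tilde G\tilde Q+A',
 \qquad A'\in{\mathcal A},
\end{equation}
is a local isomorphism at $(Q,G,0)$ onto the monic polynomials of degree $M$.

Let $X$ have coordinates $\tilde Q$, $\tilde G$, $A\in{\mathcal A}$,
$B\in{\mathcal E}$, $L\in U_\nu(n-2M)$ and $y,z\in\C$. Its dimension is
$M+(n-M)+2$. Define
$$
 \tilde\kappa=\nu+yz,\qquad Q_+=\tilde G\tilde Q+yA,\qquad
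 Q_-=B+\frac{Q_+L}{yz}+\frac{H\tilde Q}{y}\,.
$$
Their Wronskian is holomorphic on $X$, as it equals
$$
 \tilde\varphi\ =\ W_{\tilde\kappa}(Q_+,B)+W_{\tilde\kappa}(A,H\tilde Q)
 +Q_+Q_+^\sigma L+z\chi\,\tilde GH\tilde Q\tilde Q^\sigma .
$$
When $y=0$, identity~\eqref{Wscale} turns this into
\begin{equation}\label{yzero}
 \tilde\varphi\ =\ \chi^{-1}W_\kappa(\tilde Q,\,\tilde GB-HA)
 +\chi\,\tilde Q\tilde Q^\sigma\,\tilde G\,(\tilde GL+zH).
\end{equation}

Take $S$ as in Lemma~\ref{split}. Division by $G$ gives $\chi S=GB-HA$ with
$A\in{\mathcal A}$ and $\deg B\leq n-M$. In Case II this requires that we first
change $S$ by a multiple of $HQ$. Neither this change nor a change of $B$ by an
element of ${\mathcal K}$ affects the Wronskian, so we may take
$B\in{\mathcal E}$. With $L=F_{\kappa,Q}/(\chi G^2)$, $\tilde Q=Q$,
$\tilde G=G$ and $y=z=0$, we obtain a point $p\in X$ at which
$(\tilde\kappa,\tilde\varphi)=(\nu,\varphi)$. At $p$ we have $A\neq0$, for
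otherwise $G$ would divide $\varphi$.

{\it Injectivity.}
Near $p$, the preimage of $\BB^\circ$ is the set where $yz\neq0$, and it maps
to $Y^\circ$. A point in the image determines $\tilde\kappa$, the monic
polynomial $Q_+$, and the polynomial $Q_-$ normalized by its Wronskian. From
$Q_+$ we recover $\tilde Q$, $\tilde G$ and $yA$ by~\eqref{chart}. The
components of $Q_-$ in
${\mathcal E}\oplus Q_+U_\nu(n-2M)\oplus\C H\tilde Q$ give $B$, $L/(yz)$ and
$y$. Finally $\tilde\kappa$ gives $z$. So the map is injective.

{\it The fiber.}
Baxter's equation for $Q_+$ defines a continuously varying eigenvalue on $X$.
It is constant near $p$ on the fiber through $p$. On that fiber, $Q_+$ and $GQ$
therefore solve the same equation.

In Case I, the polynomial $W_\nu(Q_+,Q)$ has degree less than $2m+e\leq n$,
since its leading terms cancel. By Lemma~\ref{wronski} it is zero. So
$Q_+/(GQ)$ is invariant, which forces $Q_+=GQ$. In Case II,
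Lemma~\ref{rankone} gives $Q_+=(x^N-a')Q$ for some $a'$. In either case
\eqref{chart} shows that $\tilde Q=Q$ and $yA=0$, so $y=0$.

Now \eqref{telescope} and~\eqref{yzero} give
$F_{\kappa,Q}=\chi\,\tilde G(\tilde GL+zH)$. In Case II, $\tilde a$ is thus a
root of $P$ near $a$. So $\tilde G=G$ in both cases. As $G^2$ divides
$F_{\kappa,Q}$, we get $z=0$, and $L$ is determined.

It remains to see that $A$ and $B$ are determined. By linearity, suppose that
$W_\kappa(Q,GB-HA)=0$. Then $GB-HA=x^eh(x^N)\,Q$ for a polynomial $h$.
Reduction modulo $G$ shows that $A=0$, and that $h(a)=0$ in Case II. Thus $B$
is $HQ$ times a polynomial in $x^N$. It lies in ${\mathcal K}$, so $B=0$. We
have shown that $p$ is isolated in its fiber.

By Proposition~\ref{criterion}, the map $(\tilde\kappa,\tilde\varphi)$ is a
local isomorphism at $p$. But the differential of $\tilde\kappa=\nu+yz$
vanishes at $p$. This is the desired contradiction.
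\QED

We can now describe the fibers of the Wronski variety at the twists omitted in
Section 2.

\begin{prop}\label{fiber}
Let $b=(\kappa,\varphi)$ be unitary with $\kappa^N=1$. A pair
$(Q_+,Q_-)\in\PP^M\times\PP^{n-M}$ lies in the fiber of $Y$ over $b$ if and
only if it is of one of the following kinds.
\begin{enumerate}
\item[(a)] $W_\kappa(Q_+,Q_-)$ is a non-zero multiple of $\varphi$.
\item[(b)] $Q_+$ solves~\eqref{baxter} for some $\Lambda$ of the
form~\eqref{ends}, and $Q_+=GQ$, $Q_-=HQ$. Here $G,H$ are polynomials, $G$ has
a multiplier $\chi$, the factor $Q$ is a Bethe polynomial for $\kappa\chi^2$,
and $F_{\kappa\chi^2,Q}$ is a non-zero multiple of $GH$.
\end{enumerate}
The variety $Y$ is smooth at each of these points.
\end{prop}

\noindent{\bf Proof. }
A pair of kind (a) is not a base point of the Wronski map, so it is a smooth
point of $Y$.

Near any point of the fiber, denote the variable twist by $\tilde\kappa$ and
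write the Wronskian as $\lambda$ times the variable polynomial $\varphi$.
Summing~\eqref{telescope} over an orbit gives, on $Y^\circ$,
\begin{equation}\label{mu}
 F_{\tilde\kappa,Q_+}\ =\ \mu\,Q_-/Q_+,\qquad\mbox{where}\quad
 N\lambda\mu=\tilde\kappa\,(1-\tilde\kappa^{-N}).
\end{equation}
Evaluation at a general value of $x$ shows that $\mu$ extends holomorphically
to $Y$.

Suppose that $\lambda=0$ at our point. Then $Q_-/Q_+$ has multiplier $\kappa$.
Write $Q_+=GQ$, where $Q$ is monic and reduced and $G$ has a multiplier $\chi$.
Then $Q_-=HQ$ for a polynomial $H$. By~\eqref{Fscale} and~\eqref{mu} we have
$F_{\kappa\chi^2,Q}=\mu\chi GH$, so $Q$ is a Bethe polynomial. Put $m=\deg Q$
and $\kappa\chi^2=\omega^e$ with $0\leq e<N$. Since $GH$ is a non-zero element
of $U_{\kappa\chi^2}(n-2m)$, we have $2m+e\leq n$. Proposition~\ref{simple}
gives $\mu\neq0$, so the pair is of kind (b).

Conversely, take a pair of kind (b), and define $m$, $e$ and $D$ as before.
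Regard $G$ and $H$ as binary forms of degrees $M-m$ and $n-M-m$. By
Proposition~\ref{simple}, the zeros of $GH$ in $\C^*$ are simple, and its zeros
at $0$ and $\infty$ have order less than $N$. Lemma~\ref{endpoints} now shows
that $G$ and $H$ have no common zero on $\PP^1$. Hence the map
\begin{equation}\label{bezout}
 (A,B)\ \longmapsto\ GB-HA,\qquad \deg A\leq M,\quad\deg B\leq n-M,
\end{equation}
is onto the polynomials of degree at most $n-m$. Its kernel has dimension
$m+1$.

Let $Z\subset\C\times\PP^M\times\PP^{n-M}$ be the scheme defined by
$\tilde\kappa-\kappa$ and the coefficients of $W_{\tilde\kappa}$. In degrees at
most $n-m$, the kernel of $W_{\kappa\chi^2}(Q,\cdot)$ is
$Q\cdot U_{\kappa\chi^2}(n-2m)$, of dimension $D+1$. By~\eqref{Wscale}, the
tangent space to $Z$ at our pair has dimension $(m+1)+(D+1)-2=m+D$. On the
other hand, moving the $m$ coefficients of $Q$ and the $D$ factors $x^N-a$ of
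$GH$ gives a family of dimension $m+D$ in $Z$. So $Z$ is smooth at our pair.

Work in affine charts of the two projective spaces, near our pair. The closure
of the graph of $W_{\tilde\kappa}/(\tilde\kappa-\kappa)$ is a chart $X'$ of the
blow-up along $Z$, and so it is smooth. The values taken over our pair are the
derivatives of the Wronskian in the directions $(1,A,B)$, namely
$$
 \chi\,QQ^\sigma GH+\chi^{-1}W_{\kappa\chi^2}(Q,\,GB-HA).
$$
By Lemma~\ref{split} and the surjectivity of~\eqref{bezout}, these include a
non-zero multiple of $\varphi$. Thus our pair lies in the fiber of $Y$ over
$b$. Since $\mu\neq0$ there, \eqref{mu} shows that
$\lambda/(\tilde\kappa-\kappa)$ extends to a unit on $Y$. It follows that $Y$
is locally isomorphic to $X'\times\C^*$.
\QED

\noindent{\bf Proof of Theorem~\ref{main}. }
Fix a unitary point $b$ and a polynomial $\Lambda$ of the form~\eqref{ends}.
We count the points of $\pi^{-1}(b)$ with this value of $\Lambda$. If
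$\kappa^N\neq1$, Proposition~\ref{generic} gives one point when (a) holds and
none otherwise.

Let $\kappa^N=1$. Condition (a) gives $F_{\kappa,Q_+}=0$, so
Lemma~\ref{rankone} shows that it excludes both condition (b) and points of
kind (b). Suppose (a) holds and \eqref{baxter} has two independent solutions of
degree at most $M$. By Lemma~\ref{wronski}, some non-zero combination $Q'$ of
them has $W_\kappa(Q',Q_-)=0$. Write $Q'=GQ$ and $Q_-=HQ$ with $Q$ reduced, as
above. By Lemma~\ref{rankone} and~\eqref{Fscale}, $Q$ is a Bethe polynomial
whose sum~\eqref{FM} is zero. Since $GH\neq0$, it satisfies $2m+e\leq n$,
contrary to Proposition~\ref{simple}. The same argument applies
to~\eqref{dual}. So (a) gives exactly one point.

Next suppose that a polynomial solution $Q$ of least degree has
$F_{\kappa,Q}=x^kP(x^N)$ with $P(0)\neq0$. By Lemma~\ref{rankone}
and~\eqref{Fscale}, this holds whenever there is a point of kind (b).
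Minimality gives $Q=x^\alpha Q^\circ$, where $0\leq\alpha<N$ and $Q^\circ$ is
reduced. Taking it monic, $Q^\circ$ is a Bethe polynomial for
$\kappa\omega^{2\alpha}=\omega^e$, of some degree $m$. By
Proposition~\ref{simple}, its sum~\eqref{FM} is a multiple of $x^eP(x^N)$,
where $P$ has $D$ simple roots. The points of kind (b) are the pairs
$$
 Q_+=x^\alpha Q^\circ P_1(x^N),\qquad Q_-=x^{e-\alpha}Q^\circ P_2(x^N),
 \qquad P_1P_2=P,
$$
which satisfy the degree bounds. Here $\alpha$ is $0$ or $e$ by
Lemma~\ref{endpoints}(1), so $Q_-$ is a polynomial.

The two numbers $M-\deg Q_+$ and $n-M-\deg Q_-$ have sum $n-2m-e-ND$, which
lies in $[0,N)$. By Lemma~\ref{endpoints}(2), one of them is divisible by $N$.
Hence both are non-negative if and only if the first lies in $[0,N)$, that is,
if and only if $\deg P_1=j$. The number of points is therefore $\binom Dj$.

In all cases $\pi^{-1}(b)$ is a finite set of smooth points. By
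Proposition~\ref{criterion}, the proper map $\pi$ is an unramified covering
near $b$. By Proposition~\ref{generic} and continuity, the multiplicity of
$\Lambda$ is the number of points that we have counted.
\QED

\noindent{\bf Proof of Theorem~\ref{roots}. }
By Proposition~\ref{simple}, it remains to show that each root $a$ of $P$ is
real. Let a bar denote conjugation of coefficients. At a unitary point of
$\BB^\circ$ with $\varphi$ monic and distinct $x_j$, Lemma~\ref{facts} gives
$\Lambda(\omega x_j)=\kappa\bar\Lambda(x_j)$. The same holds at $x=0$, so
$\Lambda(\omega x)=\kappa\bar\Lambda(x)$. Conjugating~\eqref{baxter} now shows
that $\bar Q_+(x/\omega)$ solves the same equation as $Q_+$. These two
polynomials are proportional, by the proof of Proposition~\ref{generic}.

Take $M=m+N$. By Proposition~\ref{fiber}, there is a point of $Y$ over
$(\kappa,\varphi)$ with $Q_+=(x^N-a)Q$. Since $\pi$ is a local isomorphism
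there, it is a limit of points of the sort just considered. So $Q_+$ is
proportional to $(x^N-\bar a)\,\bar Q(x/\omega)$. As $Q$ is reduced,
$a=\bar a$.
\QED

\section{Applications and future directions}

Suppose that $n$ is even and the chain is periodic. The loop algebra
of~\cite{DFM} acts on the sectors whose total spin $n/2-M$ is divisible by
$N$. These have $\kappa=1$, and Theorem~\ref{main} takes the form predicted
in~\cite{FM1,FM2}.

\begin{cor}
Let $n$ be even, $\zeta=1$, and all $x_j$ positive. Then
$$
 \bigoplus_{M\equiv n/2\bmod N}\HH_M\ =\ \bigoplus_Q V_Q ,
$$
where $Q$ runs over all Bethe polynomials for $\kappa=1$ whose degree $m$ is
congruent to $n/2$ modulo $N$. The spaces $V_Q$ are the distinct joint
eigenspaces of $T(x)$. If $D=(n-2m)/N$, then
$$
 \dim\,(V_Q\cap\HH_{m+Nj})=\binom Dj\qquad\mbox{and}\qquad\dim V_Q=2^D .
$$
\end{cor}

\noindent{\bf Proof. }
Condition (a) cannot hold, since $W_1$ vanishes at $0$. By
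Lemma~\ref{endpoints}, applied with $Q_-=Q_+$, a solution of least degree in
(b) has $Q(0)\neq0$ and $\deg Q\equiv M$. So it is a multiple of a Bethe
polynomial. Conversely, each Bethe polynomial of such a degree gives a
$\Lambda$ of the form~\eqref{ends}, and $F_{1,Q}(0)\neq0$. It is determined by
$\Lambda$, by Lemma~\ref{rankone}. Now apply Theorems~\ref{main}
and~\ref{roots}.
\QED

The number $b_m$ of these Bethe polynomials of degree $m$ is thus determined by
$$
 \sum_{M\equiv n/2}\binom nM z^{(n-2M)/N}\ =\
 \sum_{m\equiv n/2}b_m\,(z+z^{-1})^{(n-2m)/N}.
$$
For $N=3$ and $n=6$ this gives $b_0=1$ and $b_3=18$.

The proof also labels the vectors inside a multiplet by exact strings, in the
manner of~\cite{Kor,MLP}.

\begin{cor}
Let $\Lambda$, $Q$, $P$ and $j$ be as in Theorem~\ref{main}{\rm (b)}. As the
twist tends to $\kappa$ along the unit circle, the eigenlines whose
eigenvalues tend to $\Lambda$ converge to an orthogonal decomposition of its
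eigenspace. Their polynomials $Q_+$ converge, up to scalars, to
$Q\cdot P_1(x^N)$, where $P_1$ runs once over the monic divisors of $P$ of
degree $j$.
\end{cor}

\noindent{\bf Proof. }
These limits are the points of $Y$ counted in the proof of
Theorem~\ref{main}, and one sheet of $\pi$ passes through each. The proof of
Proposition~\ref{criterion} shows that the projection attached to a sheet is
holomorphic. It is an orthogonal projection at unitary points.
\QED

Our arguments make no use of the loop algebra. They determine the eigenspaces
$V_Q$, but they do not by themselves show that each is an irreducible module.
For that, one would like to extend the computation of the highest weight
in~\cite{Deg} from regular Bethe vectors to all Bethe polynomials. Positivity
of the $x_j$ cannot simply be dropped: for $Q=1$, the polynomial $P$ is formed
from every $N$th coefficient of $\varphi$, so a complex choice of the $x_j$ can
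give it a repeated root. It would also be interesting to extend the local
models of Section 4 to higher spin and to the eight-vertex model.

\begin{thebibliography}{99}

\bibitem{Bax} R.~J.~Baxter, {\it Completeness of the Bethe ansatz for the six
and eight-vertex models}, J. Stat. Phys. {\bf 108} (2002), 1--48.

\bibitem{CLV} D.~Chernyak, S.~Leurent and D.~Volin, {\it Completeness of
Wronskian Bethe equations for rational $\mathfrak{gl}_{m|n}$ spin chains},
Comm. Math. Phys. {\bf 391} (2022), 969--1045.

\bibitem{Deg} T.~Deguchi, {\it Regular XXZ Bethe states at roots of unity as
highest weight vectors of the $sl_2$ loop algebra}, J. Phys. A {\bf 40}
(2007), 7473--7508.

\bibitem{DFM} T.~Deguchi, K.~Fabricius and B.~M.~McCoy, {\it The $sl_2$ loop
algebra symmetry of the six-vertex model at roots of unity}, J. Stat. Phys.
{\bf 102} (2001), 701--736.

\bibitem{FM1} K.~Fabricius and B.~M.~McCoy, {\it Bethe's equation is
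incomplete for the XXZ model at roots of unity}, J. Stat. Phys. {\bf 103}
(2001), 647--678.

\bibitem{FM2} K.~Fabricius and B.~M.~McCoy, {\it Evaluation parameters and
Bethe roots for the six-vertex model at roots of unity}, in: MathPhys Odyssey
2001, Birkh\"auser, 2002, 119--144.

\bibitem{HJM} J.~Hou, Y.~Jiang and Y.~Miao, {\it Rational $Q$-systems at root
of unity I. Closed chains}, SciPost Phys. {\bf 16} (2024), 129.

\bibitem{Kor} C.~Korff, {\it Auxiliary matrices on both sides of the equator},
J. Phys. A {\bf 38} (2005), 47--67.

\bibitem{MLP} Y.~Miao, J.~Lamers and V.~Pasquier, {\it On the $Q$ operator and
the spectrum of the XXZ model at root of unity}, SciPost Phys. {\bf 11}
(2021), 067.

\bibitem{MTV1} E.~Mukhin, V.~Tarasov and A.~Varchenko, {\it Bethe algebra of
homogeneous XXX Heisenberg model has simple spectrum}, Comm. Math. Phys.
{\bf 288} (2009), 1--42.

\bibitem{MTV2} E.~Mukhin, V.~Tarasov and A.~Varchenko, {\it Schubert calculus
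and representations of the general linear group}, J. Amer. Math. Soc.
{\bf 22} (2009), 909--940.

\bibitem{TV} V.~Tarasov and A.~Varchenko, {\it Completeness of Bethe vectors
and difference equations with regular singular points}, Internat. Math. Res.
Notices (1995), no.~13, 637--669.

\bibitem{WYCS} Y.~Wang, W.-L.~Yang, J.~Cao and K.~Shi, {\it Off-Diagonal Bethe
Ansatz for Exactly Solvable Models}, Springer, 2015.

\end{thebibliography}

\end{document}
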